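\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\ve}{\mathbf e}
\newcommand{\vg}{\mathbf g}
\newcommand{\vm}{\mathbf m}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\vth}{\boldsymbol\theta}
\newcommand{\veta}{\boldsymbol\eta}
\newcommand{\vdel}{\boldsymbol\delta}
\newcommand{\vxi}{\boldsymbol\xi}
\newcommand{\vzeta}{\boldsymbol\zeta}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\calM}{\mathcal M}
\DeclareMathOperator*{\argmin}{argmin}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

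\begin{document}

\title{Regularized estimation for ill-conditioned sparse regression: a square-root law in the condition number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the condition number $\kappa$ of the design enters the prediction error of polynomial-time sparse regression. For an $s$-sparse vector in dimension $p$, the Lasso and the Dantzig selector lose a factor $\kappa$ relative to best subset selection. We show that a Dantzig-type linear program with a second family of constraints loses only $\sqrt\kappa$. For Gaussian designs with known covariance, an iterated version needs $O(s\sqrt\kappa\log p)$ observations in place of $O(s\kappa\log p)$, for every covariance matrix and every support. At a logarithmic cost, the covariance can be replaced by an unlabeled time series, which may have long memory. Under a published hardness assumption for sparse principal component analysis with a negative spike, we prove that the exponent $1/2$ is optimal among all polynomial-time estimators, with sparse or dense output, throughout the range $\kappa=s^a$, $0<a\le2$.
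\end{abstract}

\section{Introduction}

Strongly correlated predictors are common in high-dimensional regression, for instance when they are asset returns, neighboring voxels or lags of a persistent series. Consider the linear model
\begin{equation}
\label{eqn:model}
y_i=\vx_i^\top\vth+\varepsilon_i,\qquad i=1,\ldots,n,
\end{equation}
where $\vth\in\R^p$ has at most $s$ nonzero entries and the $\varepsilon_i$ are i.i.d.\ $N(0,\sigma_0^2)$, independent of the predictors. Write $\hat S_n=n^{-1}\sum_{i=1}^n\vx_i\vx_i^\top$ and $\hat\vb=n^{-1}\sum_{i=1}^n\vx_iy_i$. The prediction error of an estimator $\hat\vth$ is $(\hat\vth-\vth)^\top\Sigma(\hat\vth-\vth)$, where $\Sigma=\hat S_n$ for a fixed design and $\Sigma=\E\vx_i\vx_i^\top$ for a random one. We measure collinearity through the class
\begin{equation}
\label{eqn:class}
\calM(\kappa)=\Big\{\Sigma:\ \max_j\Sigma_{jj}\le1,\ \lambda_{\min}(\Sigma)\ge1/\kappa\Big\},\qquad\kappa\ge1.
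\end{equation}
Up to a scalar factor, it contains every covariance matrix with condition number at most $\kappa$.

Best subset selection has error of order $\sigma_0^2s\log(p)/n$ whatever the value of $\kappa$ \cite{rwy11}, but it searches over $\binom ps$ supports. The Lasso \cite{tib96} and the Dantzig selector \cite{ct07} run in polynomial time and pay for collinearity twice. First, their error bound is $\kappa\sigma_0^2s\log(p)/n$ \cite{brt09}. Second, for Gaussian designs this bound is established when $n$ is at least of order $\kappa s\log p$ \cite{rwy10}. How much of the factor $\kappa$ must be paid by an efficient method is a basic open question about sparse regression.

Several results suggest that nothing can be saved. Zhang, Wainwright and Jordan \cite{zwj14} proved, assuming $\mathrm{NP}\not\subset\mathrm{P/poly}$, that the thresholded Lasso has the optimal dependence on the restricted eigenvalue among efficient estimators with $s$-sparse output. Related barriers for sparse output appear in \cite{gvv24} and, very recently, in \cite{lmw26}. Coordinate-separable penalties are treated in \cite{zwj17}. None of these bounds covers general estimators with dense output. For such estimators, \cite{bdt24,kkmr24} give evidence that about $s^2$ observations are needed when $\Sigma$ is unknown. Their instances have $\kappa=O(s)$, which again agrees with the Lasso. On the algorithmic side, the factor $\kappa$ has been reduced under extra structure: a precision graph of small treewidth \cite{kkmr21}, few outlying eigenvalues or latent factors \cite{kkmr23,kkmr24}, a partly randomized design \cite{buhai25}, or a random support \cite{cms25}. To our knowledge, the best polynomial-time bound that is linear in $s$ and valid for all of $\calM(\kappa)$ and all supports has remained linear in $\kappa$, even when $\Sigma$ is known.

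In this paper we show that the answer for fixed designs and for known Gaussian designs is $\sqrt\kappa$. The upper bounds are unconditional and hold for every $\kappa$. The matching lower bound is conditional on the hardness assumption of \cite{bdt24} and covers $\kappa=s^a$ with $0<a\le2$.

\subsection{Method and key assumptions}
\label{subsec:method}

The vector $\vth$ is a linear functional $\Sigma^{-1}\vb$ of the precision matrix, with $\vb=\E\hat\vb$. Chen, Xu and Wu \cite{cxw16}, building on \cite{ct07,cll11}, estimate such functionals directly by
\begin{equation}
\label{eqn:direct}
\argmin_{\veta\in\R^p}\big\{|\veta|_1:\ |\hat S_n\veta-\hat\vb|_\infty\le\lambda\big\}.
\end{equation}
Their argument uses only the feasibility of the target and entrywise control of $\hat S_n-\Sigma$, which is why it tolerates long memory. We apply this idea to $p+1$ functionals together: to $\Sigma^{-1}\vb$, and to $\Sigma^{-1}\ve_j$ for each coordinate vector $\ve_j$. The latter are dense in general. However, the equations $\Sigma\vm=\ve_j$ always have approximate solutions with small variance and moderate $\ell^1$ norm (Lemma \ref{lem:exist}), and approximate solutions suffice.

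To see where the gain comes from, let $\vdel=\hat\vth-\vth$ and note that
\begin{equation}
\label{eqn:holder}
\vdel^\top\hat S_n\vdel\le|\vdel|_1\,|\hat S_n\vdel|_\infty .
\end{equation}
Program (\ref{eqn:direct}) keeps the second factor at the noise level $\lambda$, but it lets the first grow to $s\kappa\lambda$. Yet each coordinate of $\vth$ can be estimated with accuracy $\sqrt\kappa\lambda$. We enforce both accuracies at once. Let
\begin{equation}
\label{eqn:mj}
\vm_j\in\argmin_{\vm\in\R^p}\Big\{\vm^\top\hat S_n\vm:\ |\hat S_n\vm-\ve_j|_\infty\le\frac1{4s}\Big\},\qquad\nu_j=(\vm_j^\top\hat S_n\vm_j)^{1/2},
\end{equation}
with $\nu_j=\infty$ if the constraint set is empty. The proposed estimator $\hat\vth$ solves the linear program
\begin{equation}
\label{eqn:lp}
\begin{aligned}
\text{minimize}_{\veta\in\R^p}\quad&|\veta|_1\\
\text{subject to}\quad&|\hat S_n\veta-\hat\vb|_\infty\le\lambda,\\
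&|\vm_j^\top(\hat S_n\veta-\hat\vb)|\le\nu_j\lambda\quad\text{for all $j$ with }\nu_j<\infty .
\end{aligned}
\end{equation}
A random design with $n\ll s\kappa$ rows may give $\nu_j=\infty$. In that regime we take the $\vm_j$ from the population and impose the two accuracies alternately, on separate halves of the sample.

The ingredients have precedents. Program (\ref{eqn:mj}) is the one used by Javanmard and Montanari \cite{jm14} to debias the Lasso, with a different tolerance; see also \cite{zz14}. Juditsky and Nemirovski \cite{jn11} use constraints like the last ones in (\ref{eqn:lp}) to bound the error in the coefficients. Pathak and Ma \cite{pm24} show that thresholded least squares is minimax for the coefficients under an eigenvalue bound, while the Lasso is not. Thresholding a $\Sigma^{-1}$-weighted correction of a pilot estimate appears in \cite{jzj22}, and shrinking $\ell^1$ balls appear in \cite{anw12}. What is new is their combination through (\ref{eqn:holder}), the resulting prediction rate and sample size, and the lower bound.

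Next we state the assumptions. For a fixed design an eigenvalue bound is more than we need. We say that a positive semidefinite matrix $S$ satisfies $\mathbf C(s,\kappa)$ if
\begin{equation}
\label{eqn:C}
|\vv|_\infty^2\le\kappa\,\vv^\top S\vv\qquad\text{whenever }|\vv|_1\le4s|\vv|_\infty .
\end{equation}
This holds if $\lambda_{\min}(S)\ge1/\kappa$, and more generally if $\max_j(S^{-1})_{jj}\le\kappa$. It can also hold for $S=\hat S_n$ with $p\gg n$, as the proof of Proposition \ref{prop:unknown} shows. The cone in (\ref{eqn:C}) is of the type used in \cite{kkmr24}.

The following assumption is used only for the lower bound. For an integer $h\ge2$ put $d=h^2$. Let $\vv$ be uniform over the vectors in $\{0,\pm1\}^d$ with exactly $h$ nonzero entries, let $\bar\vv=(-1,\vv^\top)^\top$, and set
\[
P_{\vv}=N\Big(0,\ \Id_{d+1}-\frac{\bar\vv\bar\vv^\top}{h+2}\Big),\qquad Q=N(0,\Id_{d+1}).
\]

\noindent\textbf{Assumption NS.} Fix any $\alpha>0$. Given $\lfloor h^{2-\alpha}\rfloor$ independent observations, either all from $Q$ or all from $P_{\vv}$ with one hidden $\vv$, no randomized polynomial-time test has both error probabilities tending to zero as $h\to\infty$.

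\medskip
This is a special case of the assumption on negatively spiked sparse principal component analysis made by Buhai, Ding and Tiegel \cite{bdt24}. They support it with low-degree and statistical query lower bounds; see also \cite{kkmr24}. As is customary for Gaussian problems, we ignore the rounding of real numbers when we speak of polynomial time.

\section{Main results}

We treat fixed designs first, then Gaussian designs with known covariance, then designs whose covariance must be estimated. The lower bound comes last.

For a vector $\va$, $|\va|_q$ is its $\ell^q$ norm, $|\va|=|\va|_2$, $\va_J$ is its restriction to the index set $J$, and $|\va|_{(s)}$ is the sum of its $s$ largest absolute entries. For a matrix $S$, $|S|_\infty$ is the largest absolute entry and $\rho(S)$ is the spectral norm. If $S$ is positive semidefinite, $\|\va\|_S=(\va^\top S\va)^{1/2}$. The symbols $c,C,C_1,C_2$ denote positive universal constants unless stated otherwise. We assume $p\ge3$ and $1\le s\le p$. The estimators use $s$ and a number $\sigma>0$ with $\sigma\ge\sigma_0$. Throughout,
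\[
\phi=(\log(p)/n)^{1/2},\qquad\lambda=4\sigma\phi .
\]

\subsection{Convergence rates for fixed designs}

\begin{thm}[Fixed design]
\label{thm:fixed}
Let the design be deterministic with $\max_j(\hat S_n)_{jj}\le4$, and let $\vth\in\R^p$ be arbitrary. With probability at least $1-4/p$, the estimator (\ref{eqn:lp}) satisfies
\begin{equation}
\label{eqn:oracle}
|\hat\vth-\vth|_1\le\min_{|J|\le s}\Big\{8\lambda\sum_{j\in J}\nu_j+4|\vth_{J^c}|_1\Big\},\qquad\|\hat\vth-\vth\|_{\hat S_n}^2\le2\lambda|\hat\vth-\vth|_1 .
\end{equation}
If $\hat S_n$ satisfies $\mathbf C(s,\kappa)$, then $\max_j\nu_j\le\sqrt\kappa$. If in addition $\vth$ is $s$-sparse, then on the same event
\begin{equation}
\label{eqn:fixedrate}
\|\hat\vth-\vth\|_{\hat S_n}^2\le256\,\sqrt\kappa\,\frac{\sigma^2s\log p}{n}.
\end{equation}
\end{thm}

The estimator does not use $\kappa$, and by (\ref{eqn:oracle}) only the collinearity of the active predictors matters.

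\begin{rmk}
The gain does not come from a sharper analysis of the classical estimators. Let $\hat S_n\in\calM(\kappa)$ be block diagonal, with $s/2$ blocks of size two having unit diagonal and off-diagonal entry $1-1/\kappa$, followed by an identity block. Let $\vth=(K,-K)$ on each block of size two, and let $(\xi_1,\xi_2)$ be the corresponding part of $\hat\vb-\hat S_n\vth$. Once $K$ is large, both (\ref{eqn:direct}) and the Lasso at level $\lambda$ satisfy $\hat S_n\hat\vth-\hat\vb=(-\lambda,\lambda)$ on that block. The block then contributes at least $\kappa(2\lambda-\xi_1+\xi_2)^2/2$ to the error, a quantity with mean at least $2\kappa\lambda^2$. The total is of order $\kappa s\lambda^2$.
\end{rmk}

\subsection{Sample size for Gaussian designs with known covariance}
\label{subsec:known}

Suppose that we have $2n$ observations with $\vx_i$ i.i.d.\ $N(0,\Sigma)$. Compute $\hat S_n$ and $\hat\vb$ from the first $n$ of them. For $\vu\in\R^p$ define the recentered version of (\ref{eqn:direct}),
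\begin{equation}
\label{eqn:recenter}
\veta(\vu)\in\argmin_{\veta\in\R^p}\big\{|\veta-\vu|_1:\ |\hat S_n\veta-\hat\vb|_\infty\le\lambda\big\}.
\end{equation}
Least squares solutions are feasible, so $\veta(\vu)$ exists. Ties are broken by a fixed rule.

The procedure takes a $p\times p$ matrix $M$, a number $\Lambda\ge1$, a positive bound $R_0\ge|\vth|_1$, and index sets $I_t\subset\{n+1,\ldots,2n\}$. Put
\begin{equation}
\label{eqn:T}
R_t=2^{-t}R_0,\qquad R_*=432\Lambda\sigma\phi,\qquad T=\min\{t\ge0:R_t\le R_*\}.
\end{equation}
Starting from $\vu_0=0$, repeat the following for $t=0,\ldots,T-1$.
\begin{enumerate}
\item \emph{Fit.} Compute $\veta_t=\veta(\vu_t)$.
\item \emph{Correct.} Compute $\vz_t=\veta_t+|I_t|^{-1}M^\top\sum_{i\in I_t}\vx_i(y_i-\vx_i^\top\veta_t)$.
\item \emph{Sparsify.} Keep the $s$ entries of $\vz_t$ that are largest in absolute value, round them to the nearest multiple of $R_{t+1}/s$, and set the others to zero. Call the result $\vu_{t+1}$.
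\end{enumerate}
The output is $\check\vth=\veta(\vu_T)$.

\begin{thm}[Known covariance]
\label{thm:known}
Let $\Sigma\in\calM(\kappa)$ and let $\vth$ be $s$-sparse. Take $M=\Sigma^{-1}$, $\Lambda=11s\sqrt\kappa$ and $I_t=\{n+1,\ldots,2n\}$ for all $t$. If
\begin{equation}
\label{eqn:samplesize}
n\ge C_1s\sqrt\kappa\log p
\end{equation}
and $T\le p^s$, then with probability at least $1-C_2/p$ we have $|\vu_T-\vth|_1\le R_T$ and
\begin{equation}
\label{eqn:knownrate}
\|\check\vth-\vth\|_\Sigma^2\le C_2\sqrt\kappa\,\frac{\sigma^2s\log p}{n}.
\end{equation}
\end{thm}

The procedure solves $T+1$ linear programs, and $T$ is logarithmic in $R_0/(\sigma\phi)$. Thus the condition $T\le p^s$ is very mild. The rounding step lets us reuse the same data at every stage, so the size of the signal does not appear in (\ref{eqn:samplesize}). The theorem extends the range in which $o(p)$ observations suffice for all of $\calM(\kappa)$ from $\kappa\ll p/(s\log p)$ to $\kappa\ll\{p/(s\log p)\}^2$.

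\begin{rmk}
If $\sigma_0=0$, we may take $\sigma$ so small that $R_T<\min_{j:\theta_j\ne0}|\theta_j|$, subject to $T\le p^s$. Then the support of $\vu_T$ contains that of $\vth$, and least squares on this support returns $\vth$ almost surely. Hence $O(s\sqrt\kappa\log p)$ correlated Gaussian measurements give exact recovery.
\end{rmk}

\subsection{Unknown covariance and time series predictors}

Entrywise knowledge of $\Sigma$ is enough. Let $\tilde S$ be an estimate of $\Sigma$ that is independent of the labeled sample; we condition on it. With $\mu=1/(144s)$, apply (\ref{eqn:direct}) to the coordinate vectors:
\begin{equation}
\label{eqn:mtilde}
\tilde\vm_j\in\argmin_{\vm\in\R^p}\big\{|\vm|_1:\ |\tilde S\vm-\ve_j|_\infty\le2\mu\big\}.
\end{equation}
No sparsity of $\Sigma^{-1}$ is assumed.

\begin{thm}[Unlabeled data]
\label{thm:unlabeled}
In the setting of Section \ref{subsec:known}, let $\Sigma\in\calM(\kappa)$, let $\vth$ be $s$-sparse, and suppose that $|\tilde S-\Sigma|_\infty\le4\mu^2/\kappa$. Let $B=\max\{1,\lceil\log_2(R_0/(\sigma\phi))\rceil\}$ and assume $B\le p$. Take $M=(\tilde\vm_1,\ldots,\tilde\vm_p)$, $\Lambda=15s\sqrt{\kappa B}$, and disjoint sets $I_t$ of size $\lfloor n/B\rfloor$. If $n\ge C_1(s\sqrt{\kappa B}+B)\log p$, then with probability at least $1-C_2/p$,
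\[
\|\check\vth-\vth\|_\Sigma^2\le C_2\sqrt{\kappa B}\,\frac{\sigma^2s\log p}{n}.
\]
\end{thm}

The unlabeled data may be strongly dependent. Let $\tilde S$ be the matrix of sample second moments of $n_u$ consecutive values of a linear process $\sum_{m\ge0}\Psi_m\vxi_{i-m}$ with covariance $\Sigma$. Assume that the innovations have i.i.d.\ standardized sub-Gaussian entries, and that each row of $\Psi_m$ has Euclidean norm at most $C_0\max(1,m)^{-\beta}$, where $\beta>1/2$ and $\beta\notin\{3/4,1\}$. By \cite[Lemma VI.2]{cxw16} and the union bound, with probability at least $1-2/p$,
\begin{equation}
\label{eqn:cxw}
|\tilde S-\Sigma|_\infty\le C'n_u^{-\beta'}\log p,\qquad\beta'=\min(2\beta-1,1/2).
\end{equation}
Here $C'$ depends on $\beta$, $C_0$ and the sub-Gaussian constant. A series of length of order $(\kappa s^2\log p)^{1/\beta'}$ therefore suffices for Theorem \ref{thm:unlabeled}.

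If the labeled sample is large enough, no side information is needed.

\begin{prop}
\label{prop:unknown}
Let $\Sigma\in\calM(\kappa)$ and let $\vth$ be $s$-sparse. Assume either (i) the $\vx_i$ are i.i.d.\ $N(0,\Sigma)$ and $n\ge C_1\kappa s^2\log p$; or (ii) $|\hat S_n-\Sigma|_\infty\le1/(32\kappa s^2)$ with probability at least $1-2/p$. Then, with probability at least $1-C_2/p$, the estimator (\ref{eqn:lp}) satisfies $\|\hat\vth-\vth\|_\Sigma^2\le C_2\sqrt\kappa\,\sigma^2s\log(p)/n$.
\end{prop}

By (\ref{eqn:cxw}), case (ii) covers predictors that form a linear process with short or long memory.

\subsection{Optimality of the square root}

\begin{thm}[Lower bound]
\label{thm:lower}
Assume NS. Fix $\gamma\in(0,1/2)$ and rational numbers $a_1\in(0,2]$, $a_2\ge1+a_1/2$ and $a_3>0$. Let
\[
\kappa=s^{a_1},\qquad p=\lceil s^{a_2}\rceil,\qquad n=\lceil s^{a_3}\rceil,\qquad\sigma_0=1.
\]
Consider either of the following settings.
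\begin{enumerate}
\item[(i)] $a_3\ge a_1$, the $\vx_i$ are i.i.d.\ $N(0,\Sigma)$, and the estimator is given $\Sigma$.
\item[(ii)] $a_3\ge a_2$, the design is fixed, and $\Sigma=\hat S_n$.
\end{enumerate}
Then no randomized polynomial-time estimator $\hat\vth\in\R^p$ satisfies
\begin{equation}
\label{eqn:toogood}
\Prob\Big(\|\hat\vth-\vth\|_\Sigma^2\le\kappa^{1/2-\gamma}\frac sn\Big)\ge\frac12
\end{equation}
for all large $s$, all designs for which $\Sigma$ has its eigenvalues in $[1/\kappa,1]$, and all $s$-sparse $\vth$ with $|\vth|_\infty\le1$.
\end{thm}

Theorem \ref{thm:lower} also bounds the sample size. If $a_1<2$, take any rational $a_3\in[a_1,1+a_1/2)$ and choose $\gamma$ so small that the threshold in (\ref{eqn:toogood}) diverges. Then no efficient estimator reaches error $O(\sigma_0^2)$ from $s^{a_3}$ observations, and hence none does so from fewer. The case $a_1=2$ follows because the class of designs grows with $\kappa$. Together with Theorem \ref{thm:known}, this identifies the polynomial-time sample size as $s^{1+o(1)}\sqrt\kappa$ under NS.

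\begin{table}[ht]
\centering
\caption{Worst-case orders over $\calM(\kappa)$, omitting $\sigma^2$ and $\log p$. The lower bounds assume NS and $\kappa=s^{a_1}$ with $0<a_1\le2$; $\gamma>0$ is arbitrary.}
\label{tab:summary}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & Lasso, Dantzig & This paper & Lower bound & Best subset\\
\hline
Error, fixed design & $\kappa s/n$ & $\kappa^{1/2}s/n$ & $\kappa^{1/2-\gamma}s/n$ & $s/n$\\
Error, known $\Sigma$ & $\kappa s/n$ & $\kappa^{1/2}s/n$ & $\kappa^{1/2-\gamma}s/n$ & $s/n$\\
Sample size, known $\Sigma$ & $\kappa s$ & $\kappa^{1/2}s$ & $\kappa^{1/2-\gamma}s$ & $s$\\
\hline
\end{tabular}
\end{table}

Table \ref{tab:summary} collects the rates. The case $\kappa\asymp s$ shows three distinct sample sizes, up to factors $s^{o(1)}$. Exhaustive search needs $s$ observations. Efficient estimation with known covariance needs $s^{3/2}$. Efficient estimation with unknown covariance needs $s^2$, by the conditional results of \cite{bdt24,kkmr24}. In view of Theorem \ref{thm:unlabeled}, unlabeled data thus save a polynomial factor in the number of labels, for purely computational reasons.

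\begin{rmk}
Three questions are not settled here. For $\kappa\gg s^2$ our upper bounds remain valid, but we do not claim that they are optimal. We do not obtain (\ref{eqn:fixedrate}) from the usual restricted eigenvalue condition of order $s$ alone. Finally, without side information on $\Sigma$, we do not determine the rate for $s^2\ll n\ll\kappa s^2$.
\end{rmk}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:fixed} and Proposition \ref{prop:unknown}}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The vector $\hat\vb-\hat S_n\vth$ is $N(0,\sigma_0^2\hat S_n/n)$. Its entries have variance at most $4\sigma^2/n$, and its inner product with $\vm_j$ has variance at most $\sigma^2\nu_j^2/n$. By the Gaussian tail bound, $\vth$ violates each of the at most $2p$ two-sided constraints in (\ref{eqn:lp}) with probability at most $2p^{-2}$. So $\vth$ is feasible with probability at least $1-4/p$. We work on this event and put $\vdel=\hat\vth-\vth$.

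Since $\vth$ and $\hat\vth$ are both feasible, $|\hat S_n\vdel|_\infty\le2\lambda$. With (\ref{eqn:holder}) this gives the second bound in (\ref{eqn:oracle}). For the same reason, if $\nu_j<\infty$,
\begin{equation}
\label{eqn:coord}
|\delta_j|\le|\vm_j^\top\hat S_n\vdel|+|\hat S_n\vm_j-\ve_j|_\infty|\vdel|_1\le2\lambda\nu_j+\frac{|\vdel|_1}{4s}.
\end{equation}
Let $|J|\le s$. From $|\hat\vth|_1\le|\vth|_1$ we get $|\vdel_{J^c}|_1\le|\vdel_J|_1+2|\vth_{J^c}|_1$. Summing (\ref{eqn:coord}) over $J$ gives
\[
|\vdel|_1\le2|\vdel_J|_1+2|\vth_{J^c}|_1\le4\lambda\sum_{j\in J}\nu_j+\frac{|\vdel|_1}2+2|\vth_{J^c}|_1,
\]
which yields the first bound in (\ref{eqn:oracle}). Under $\mathbf C(s,\kappa)$, Lemma \ref{lem:exist} with $\mu=1/(4s)$ shows that $\nu_j\le\sqrt\kappa$. Taking $J$ to be the support of $\vth$, we obtain $\|\vdel\|_{\hat S_n}^2\le16\lambda^2s\sqrt\kappa$, which is (\ref{eqn:fixedrate}).
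\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unknown}]
We apply Theorem \ref{thm:fixed} conditionally on the design.

(i) Work on the event $\mathcal E_0$ of Lemma \ref{lem:design}, and choose $C_1$ so that $288s\sqrt\kappa\phi\le1$. If $|\vv|_1\le4s|\vv|_\infty$, then (\ref{eqn:rwy}) gives
\[
\|\vv\|_{\hat S_n}\ge\Big(\frac1{4\sqrt\kappa}-36s\phi\Big)|\vv|_\infty\ge\frac{|\vv|_\infty}{8\sqrt\kappa}.
\]
So $\hat S_n$ satisfies $\mathbf C(s,64\kappa)$. Hence $|\vdel|_1\le64\lambda s\sqrt\kappa$ and $\|\vdel\|_{\hat S_n}^2\le128\lambda^2s\sqrt\kappa$. Using (\ref{eqn:rwy}) again, $\|\vdel\|_\Sigma\le4\|\vdel\|_{\hat S_n}+8\lambda$, and the claim follows.

(ii) Let $r=|\hat S_n-\Sigma|_\infty\le1/(32\kappa s^2)$. The diagonal entries of $\hat S_n$ are at most $4$, and $|\vv^\top(\hat S_n-\Sigma)\vv|\le r|\vv|_1^2$ for every $\vv$. It follows that $\hat S_n$ satisfies $\mathbf C(s,2\kappa)$, so $|\vdel|_1\le8\lambda s\sqrt{2\kappa}$. Therefore $\|\vdel\|_\Sigma^2\le\|\vdel\|_{\hat S_n}^2+r|\vdel|_1^2\le16\lambda^2s\sqrt{2\kappa}+4\lambda^2$.
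\end{proof}

\subsection{Proof of Theorems \ref{thm:known} and \ref{thm:unlabeled}}

Let $\mathcal E$ be the event of Lemma \ref{lem:design}. It depends only on the first half of the sample. Both theorems rest on the following deterministic statement.

\begin{lem}
\label{lem:contract}
Suppose that $\mathcal E$ holds and $\Lambda\phi^2\le1/3840$. Suppose also that, for each $t<T$ with $|\vu_t-\vth|_1\le R_t$,
\begin{equation}
\label{eqn:correct}
|\vz_t-\vth|_{(s)}\le\frac{R_t}{24}+\Lambda\phi\big(\sigma+\|\veta_t-\vth\|_\Sigma\big).
\end{equation}
Then $|\vu_T-\vth|_1\le R_T$ and $\|\check\vth-\vth\|_\Sigma^2\le C\Lambda\sigma^2\phi^2$.
\end{lem}

\begin{proof}
Let $|\vu-\vth|_1\le R$ and $\vdel=\veta(\vu)-\vth$. On $\mathcal E$ the vector $\vth$ is feasible in (\ref{eqn:recenter}), so $|\veta(\vu)-\vu|_1\le R$. Thus
\begin{equation}
\label{eqn:l1}
|\vdel|_1\le2R,\qquad|\hat S_n\vdel|_\infty\le2\lambda .
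\end{equation}
By (\ref{eqn:holder}), $\|\vdel\|_{\hat S_n}^2\le16\sigma\phi R$. Then (\ref{eqn:rwy}) gives
\begin{equation}
\label{eqn:fit}
\|\vdel\|_\Sigma\le16(\sigma\phi R)^{1/2}+72\phi R\le8\sigma+80\phi R .
\end{equation}

We show by induction that $|\vu_t-\vth|_1\le R_t$ for $t\le T$. This holds for $t=0$. Assume it for some $t<T$. Since $R_t>R_*$, (\ref{eqn:correct}) and (\ref{eqn:fit}) give
\[
|\vz_t-\vth|_{(s)}\le\frac{R_t}{24}+9\Lambda\sigma\phi+80\Lambda\phi^2R_t\le\frac{R_t}{24}+\frac{R_*}{48}+\frac{R_t}{48}\le\frac{R_t}{12}.
\]
By Lemma \ref{lem:threshold}, the thresholded vector is within $R_t/4$ of $\vth$ in $\ell^1$. Rounding moves it by at most $R_{t+1}/2=R_t/4$. So $|\vu_{t+1}-\vth|_1\le R_{t+1}$.

Finally, $R_T\le R_*$ and $\phi R_*\le\sigma$. The first inequality in (\ref{eqn:fit}) then gives $\|\check\vth-\vth\|_\Sigma\le88(\sigma\phi R_*)^{1/2}$, as required.
\end{proof}

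For a fixed vector $\vdel$ put $V_i=\varepsilon_i-\vx_i^\top\vdel$. The pair $(\vx_i,V_i)$ is centered Gaussian, $\E\vx_iV_i=-\Sigma\vdel$, and $V_i$ has standard deviation at most $\sigma+\|\vdel\|_\Sigma$. Define
\[
\vxi_t(\vdel)=\frac1{|I_t|}\sum_{i\in I_t}M^\top(\vx_iV_i-\E\vx_iV_i).
\]
With $\vdel_t=\veta_t-\vth$, the correction step reads
\begin{equation}
\label{eqn:decomp}
\vz_t-\vth=(\Id_p-M^\top\Sigma)\vdel_t+\vxi_t(\vdel_t).
\end{equation}
In both theorems $\Lambda\phi^2\le1/3840$ if $C_1$ is large. It remains to verify (\ref{eqn:correct}).

\medskip
\noindent\underline{\bf Known covariance.} The first term in (\ref{eqn:decomp}) vanishes. Let $\mathcal U_t$ be the set of $s$-sparse vectors $\vu$ whose entries are multiples of $R_t/s$ and for which $|\vu-\vth|_1\le R_t$. This set is deterministic. There are at most $p^s$ choices of $s$ coordinates, and each coordinate has at most $2s+1\le p^2$ admissible values. So $|\mathcal U_t|\le p^{3s}$. Let $\mathcal A$ be the set of vectors in $\{0,\pm1\}^p$ with exactly $s$ nonzero entries. Then $|\mathcal A|\le p^{2s}$ and $|\vw|_{(s)}=\max_{\va\in\mathcal A}\va^\top\vw$ for every $\vw$.

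Condition on the first half of the sample, so that $\vdel=\veta(\vu)-\vth$ is fixed for each $\vu\in\mathcal U_t$. For $\va\in\mathcal A$, the variable $\va^\top\Sigma^{-1}\vx_i$ has variance $\va^\top\Sigma^{-1}\va\le\kappa s$. Apply Lemma \ref{lem:product} with $x=7s\log p\le n$. Outside an event of probability $4p^{-7s}$,
\[
|\va^\top\vxi_t(\vdel)|\le4\sqrt7\,s\sqrt\kappa\,\phi\,(\sigma+\|\vdel\|_\Sigma)\le\Lambda\phi(\sigma+\|\vdel\|_\Sigma).
\]
A union bound over $t<T$, $\vu\in\mathcal U_t$ and $\va\in\mathcal A$ costs at most $4Tp^{-2s}\le4/p$. By construction, $\vu_t\in\mathcal U_t$ whenever $|\vu_t-\vth|_1\le R_t$. Hence (\ref{eqn:correct}) holds, even though $\vu_t$ depends on the second half of the sample. Lemmas \ref{lem:contract} and \ref{lem:design} now give Theorem \ref{thm:known}.

\medskip
\noindent\underline{\bf Unlabeled data.} Lemma \ref{lem:exist}, applied to $\Sigma$, provides $\vm_j^*$ with $|\Sigma\vm_j^*-\ve_j|_\infty\le\mu$ and $|\vm_j^*|_1\le\kappa/(4\mu)$. Since $|\tilde S-\Sigma|_\infty\le4\mu^2/\kappa$, this vector is feasible in (\ref{eqn:mtilde}). Therefore
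\[
|\tilde\vm_j|_1\le\frac\kappa{4\mu},\qquad|\Sigma\tilde\vm_j-\ve_j|_\infty\le2\mu+|\tilde S-\Sigma|_\infty|\tilde\vm_j|_1\le3\mu .
\]
It follows that
\[
\|\tilde\vm_j\|_\Sigma^2=\tilde\vm_j^\top\ve_j+\tilde\vm_j^\top(\Sigma\tilde\vm_j-\ve_j)\le\sqrt\kappa\,\|\tilde\vm_j\|_\Sigma+\frac{3\kappa}4,
\]
and so $\|\tilde\vm_j\|_\Sigma\le3\sqrt\kappa/2$. If $\mathcal E$ holds and $|\vu_t-\vth|_1\le R_t$, then (\ref{eqn:l1}) gives
\[
|(\Id_p-M^\top\Sigma)\vdel_t|_{(s)}\le s\cdot3\mu\cdot2R_t=R_t/24 .
\]

Because $R_B\le\sigma\phi\le R_*$, we have $T\le B$, so there are enough disjoint sets $I_t$. For large $C_1$, $|I_t|\ge n/(2B)\ge3\log p$. The vector $\vdel_t$ is independent of the observations in $I_t$. Apply Lemma \ref{lem:product} conditionally on $\vdel_t$, with $x=3\log p$, to each coordinate of $\vxi_t(\vdel_t)$. Outside an event of probability $4Bp^{-2}\le4/p$, for all $t<T$,
\[
|\vxi_t(\vdel_t)|_{(s)}\le s|\vxi_t(\vdel_t)|_\infty\le6\sqrt6\,s\sqrt{\kappa B}\,\phi\,(\sigma+\|\vdel_t\|_\Sigma).
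\]
As $6\sqrt6<15$, this proves (\ref{eqn:correct}), and Theorem \ref{thm:unlabeled} follows. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

Regressing one coordinate of a spiked sample on the others is an idea from \cite{bpp18,bdt24,kkmr24}. In those reductions the population covariance contains the spike, so it cannot be revealed to the estimator. We instead use a \emph{sample} from the spiked model to define the population covariance. We append a small multiple of the identity to control the condition number, and we simulate the responses of the appended rows from a second sample. A direct sum then gives the whole range of $\kappa$.

Fix a rational $\alpha\in(0,1/8)$, recall that $d=h^2$, and put
\[
N=\lfloor h^{2-2\alpha}\rfloor,\qquad\omega=\frac{\sqrt N}{h\log h}.
\]
Define a distribution $\Pi$ of pairs $(A,\vv)$ as follows. Draw $\vv$ as in NS, and draw $W\in\R^{N\times d}$ with i.i.d.\ rows $N(0,\Id_d-\vv\vv^\top/(h+2))$. Let $W^\circ=W$ if $\rho(W)\le3h$ and $W^\circ=0$ otherwise. Set
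\begin{equation}
\label{eqn:A}
A=\begin{pmatrix}W^\circ/4\\ \omega\,\Id_d\end{pmatrix}\in\R^{(N+d)\times d}.
\end{equation}
The distribution $\Pi$ can be sampled in polynomial time. The matrix $W$ is a standard Gaussian matrix times a contraction, so $\Prob(W^\circ\ne W)\le e^{-d/2}$ by (\ref{eqn:opnorm}).

\begin{lem}
\label{lem:core}
Assume NS. Let $(A,\vv)\sim\Pi$ and $Y=A\vv+Z$, where $Z\sim N(0,\Id_{N+d})$ is independent of $(A,\vv)$. No randomized polynomial-time algorithm computes from $(A,Y)$ a vector $\hat\vv$ such that, for all large $h$,
\begin{equation}
\label{eqn:core}
\Prob\big(|A(\hat\vv-\vv)|^2\le N/1600\big)\ge1/5 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that such an algorithm exists. We stop it at its time bound on every input, and use it to build a test that contradicts NS.

The precision matrix of $P_{\vv}$ is $\Id_{d+1}+\bar\vv\bar\vv^\top$. Hence, for $(g,\vw)\sim P_{\vv}$ with $g\in\R$ and $\vw\in\R^d$,
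\begin{equation}
\label{eqn:conditionals}
g\mid\vw\sim N\Big(\frac{\vv^\top\vw}2,\ \frac12\Big),\qquad\vw\mid g\sim N\Big(\frac{g\vv}{h+1},\ \Id_d-\frac{\vv\vv^\top}{h+1}\Big).
\end{equation}
The marginal laws are $g\sim N(0,(h+1)/(h+2))$ and $\vw\sim N(0,\Id_d-\vv\vv^\top/(h+2))$.

\emph{One trial.} Take $2N$ unused observations, and apply one fresh uniformly random signed permutation to their last $d$ coordinates. Arrange them in two $N\times(d+1)$ arrays $(\vg,W)$ and $(\vg',W')$. Form $A$ from $W$ by (\ref{eqn:A}). Draw independent $\vzeta\sim N(0,\frac72\Id_N)$ and $\vzeta'\sim N(0,\Id_d)$, and set
\[
\tau=\min\Big\{1,\frac{\omega(h+1)}{|\vg'|}\Big\},\qquad Y_1=\frac{\vg+\vzeta}2,\qquad Y_2=\tau\frac{W'^\top\vg'}{|\vg'|}+\sqrt{1-\tau^2}\,\vzeta' .
\]
Run the algorithm on $A$ and $Y=(Y_1^\top,Y_2^\top)^\top$. Call the trial \emph{positive} if $|\vg-W\hat\vv/2|\le0.8\sqrt N$.

\emph{The spiked case.} Because of the signed permutations, the trials are i.i.d., and each has a uniformly distributed hidden vector, again denoted by $\vv$. By (\ref{eqn:conditionals}), $\vg=W\vv/2+\vxi$ with $\vxi\sim N(0,\frac12\Id_N)$ independent of $(W,\vv)$. Thus, given $(W,\vv)$, the law of $Y_1$ is $N(W\vv/4,\Id_N)$.

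With probability tending to one, $|\vg'|\ge\sqrt N/2$. On this event, for large $h$, $\tau=\omega(h+1)/|\vg'|\le3/\log h$. By (\ref{eqn:conditionals}), the law of $Y_2$ given $(\vv,\vg',W,Y_1)$ is then
\[
N\Big(\omega\vv,\ \Id_d-\frac{\tau^2\vv\vv^\top}{h+1}\Big).
\]
It differs from $N(\omega\vv,\Id_d)$ only in the direction of $\vv$. The total variation distance equals that between $N(0,1-\tau^2h/(h+1))$ and $N(0,1)$, which tends to zero. So the law of $(A,\vv,Y)$ is within $o(1)$, in total variation, of the law in the statement of the lemma.

Consequently, with probability at least $1/5-o(1)$, we have $|A(\hat\vv-\vv)|\le\sqrt N/40$, $W^\circ=W$ and $|\vxi|\le0.72\sqrt N$. In that event
\[
|\vg-W\hat\vv/2|\le|\vxi|+2|A(\hat\vv-\vv)|\le0.77\sqrt N,
\]
and the trial is positive.

\emph{The null case.} Now $\vg\sim N(0,\Id_N)$ is independent of $W,\vg',W',\vzeta,\vzeta'$ and of the randomness of the algorithm. Condition on $Y_1,W,\vg',W',\vzeta'$ and on that randomness. Then $W\hat\vv/2$ is fixed, while $\vg$ is Gaussian with covariance $\frac79\Id_N$. Among balls of a given radius, the one centered at the mean has the largest Gaussian measure \cite{anderson55}. So the trial is positive with probability at most
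\[
\Prob\big(\tfrac79\chi_N^2\le0.64N\big)\le\Prob(\chi^2_N\le0.83N)\le e^{-cN},
\]
by (\ref{eqn:lm}).

\emph{The test.} Run $\lceil\log h\rceil$ trials and reject $Q$ if one of them is positive. Both error probabilities tend to zero. For large $h$ the test uses $2N\lceil\log h\rceil\le\lfloor h^{2-\alpha}\rfloor$ observations, which contradicts NS.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose that an estimator satisfies (\ref{eqn:toogood}). Decreasing $\gamma$ if necessary, we may take it rational. Put $\alpha=\gamma/4$ and, for large $h$,
\[
s=\lceil h^{(2+4\alpha)/a_1}\rceil,\qquad L=\lfloor s/h\rfloor .
\]
Then $s$, $p$ and $n$ are polynomial in $h$. Since $a_1\le2$,
\begin{equation}
\label{eqn:sizes}
h^{2+4\alpha}\le\kappa\le4h^{2+4\alpha},\qquad L\ge\frac s{2h},\qquad Ld\le sh\le s\sqrt\kappa\le p .
\end{equation}

Let $(A,Y)$ be an input of Lemma \ref{lem:core}, with hidden vector $\vv$. Choose $k$ uniformly from $\{1,\ldots,L\}$ and set $(A_k,\vv_k)=(A,\vv)$. For $l\ne k$ draw $(A_l,\vv_l)$ independently from $\Pi$; these pairs are known to us. Define
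\[
\Sigma=\mathrm{diag}\Big(\frac{A_1^\top A_1}d,\ldots,\frac{A_L^\top A_L}d,\Id_{p-Ld}\Big),\qquad\vth=c_n(\vv_1^\top,\ldots,\vv_L^\top,0)^\top,
\]
where $c_n=h/(3\sqrt n)$ in setting (i) and $c_n=h/\sqrt n$ in setting (ii). In both settings $n\ge d$, so $\vth$ is $s$-sparse with $|\vth|_\infty\le1$. By (\ref{eqn:A}), the eigenvalues of $A_l^\top A_l/d$ lie between $\omega^2/d=N/(h^4\log^2h)$ and $9/16+\omega^2/d$. By (\ref{eqn:sizes}) they belong to $[1/\kappa,1]$ for large $h$. We now produce a design matrix $X$ and a response vector $\vy$ without knowing $\vv_k$.

\medskip
\noindent\underline{\bf Gaussian design.} Draw independent standard Gaussian matrices $G_1,\ldots,G_L\in\R^{n\times(N+d)}$ and $G_0\in\R^{n\times(p-Ld)}$. The matrix
\[
X=(G_1A_1/h,\ldots,G_LA_L/h,G_0)
\]
has i.i.d.\ $N(0,\Sigma)$ rows, given $\Sigma$. For large $h$ we have $N+d\le\kappa\le n$. So by (\ref{eqn:opnorm}), $\rho(G_k)\le3\sqrt n$ with probability at least $1-e^{-n/2}$. On this event draw $\vzeta\sim N(0,\Id_n-G_kG_k^\top/(9n))$; otherwise put $\vzeta=0$. Set
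\[
\vy=\frac1{3\sqrt n}\Big(G_kY+\sum_{l\ne k}G_lA_l\vv_l\Big)+\vzeta=X\vth+\frac{G_kZ}{3\sqrt n}+\vzeta .
\]
On the same event, $\vy-X\vth$ is exactly $N(0,\Id_n)$, conditionally on $k$ and on all the $A_l$, $\vv_l$ and $G_l$.

\medskip
\noindent\underline{\bf Fixed design.} Write $A_l=O_lU_l$, where $O_l$ has orthonormal columns and $U_l$ is $d\times d$. Let $X$ be the matrix $\sqrt n\,\mathrm{diag}(U_1/h,\ldots,U_L/h,\Id_{p-Ld})$ followed by $n-p$ zero rows. Then $X^\top X/n=\Sigma$, and the $l$-th block of $X\vth$ is $U_l\vv_l$. Take $O_k^\top Y=U_k\vv_k+O_k^\top Z$ as the $k$-th block of $\vy$. The remaining entries of $X\vth$ are known, and we add fresh standard Gaussian noise to them. Again $\vy-X\vth$ is conditionally $N(0,\Id_n)$.

\medskip
In either setting, the construction is within $o(1)$ in total variation of the following ideal experiment: the pairs $(A_l,\vv_l)$ are i.i.d.\ from $\Pi$, the data follow model (\ref{eqn:model}), and $k$ is uniform and independent of the pairs and the data. Run the estimator on $(X,\vy,\Sigma)$, and let $c_n\hat\vv_l$ be the $l$-th block of its output. Since $c_n^2/d\ge1/(9n)$,
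\[
\|\hat\vth-\vth\|_\Sigma^2\ge\frac1{9n}\sum_{l=1}^L|A_l(\hat\vv_l-\vv_l)|^2 .
\]
In the ideal experiment, (\ref{eqn:toogood}) shows that the sum is at most $9s\kappa^{1/2-\gamma}$ with probability at least $1/2$. In that event at least half of its terms are at most
\[
\frac{18s\kappa^{1/2-\gamma}}L\le36h\kappa^{1/2-\gamma}\le72h^{2+2\alpha-2\gamma}=72h^{2-6\alpha},
\]
where we used (\ref{eqn:sizes}). For large $h$ this is below $N/1600$. As $k$ is uniform and independent of these terms, $\hat\vv_k$ satisfies the inequality in (\ref{eqn:core}) with probability at least $1/4$ in the ideal experiment, and at least $1/4-o(1)$ in the construction. This contradicts Lemma \ref{lem:core}.
\end{proof}

\section{Technical lemmas}

We use two standard Gaussian bounds. By \cite[Lemma 1]{lm00}, for $x>0$,
\begin{equation}
\label{eqn:lm}
\Prob(\chi_m^2\ge m+2\sqrt{mx}+2x)\le e^{-x},\qquad\Prob(\chi_m^2\le m-2\sqrt{mx})\le e^{-x}.
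\end{equation}
By \cite[Theorem II.13]{ds01}, a standard Gaussian matrix $G$ with at most $m$ rows and at most $m$ columns satisfies
\begin{equation}
\label{eqn:opnorm}
\Prob(\rho(G)>3\sqrt m)\le e^{-m/2}.
\end{equation}

\begin{lem}[Approximate functionals]
\label{lem:exist}
Let $S$ be positive semidefinite and $0<\mu<1$. Suppose that $|\vv|_\infty^2\le\kappa\|\vv\|_S^2$ whenever $\mu|\vv|_1\le|\vv|_\infty$. Then for each $j$ there is $\vm\in\R^p$ with
\[
|S\vm-\ve_j|_\infty\le\mu,\qquad\|\vm\|_S\le\sqrt\kappa,\qquad|\vm|_1\le\kappa/(4\mu).
\]
\end{lem}

\begin{proof}
Let $f(\vm)=\frac12\|\vm\|_S^2-\ve_j^\top\vm+\mu|\vm|_1$. If $\ve_j^\top\vm\le\mu|\vm|_1$, then $f(\vm)\ge0$. Otherwise the hypothesis gives $\ve_j^\top\vm\le\sqrt\kappa\|\vm\|_S$, and $f(\vm)\ge-\kappa/2$. On each closed orthant $f$ is a quadratic function that is bounded below, so it attains its minimum there by the Frank--Wolfe theorem \cite{fw56}. Let $\vm$ be a global minimizer.

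There is a subgradient $\vzeta$ of the $\ell^1$ norm at $\vm$ such that $S\vm-\ve_j+\mu\vzeta=0$. Since $|\vzeta|_\infty\le1$, the first claim follows. Since $\vzeta^\top\vm=|\vm|_1$, we also have
\[
\|\vm\|_S^2+\mu|\vm|_1=\ve_j^\top\vm .
\]
In particular $\mu|\vm|_1\le|\vm|_\infty$, so $\ve_j^\top\vm\le\sqrt\kappa\|\vm\|_S$. Therefore
\[
0\le\mu|\vm|_1\le\sqrt\kappa\|\vm\|_S-\|\vm\|_S^2\le\kappa/4,
\]
which gives the other two claims.
\end{proof}

\begin{lem}[Thresholding]
\label{lem:threshold}
Let $\vth$ be $s$-sparse. Let $\tilde\vz$ keep the $s$ entries of $\vz$ that are largest in absolute value and be zero elsewhere. Then $|\tilde\vz-\vth|_1\le3|\vz-\vth|_{(s)}$.
\end{lem}

\begin{proof}
Let $K$ be the set of retained indices, let $J$ be a set of size $s$ containing the support of $\vth$, and put $\vw=\vz-\vth$. The sets $J\setminus K$ and $K\setminus J$ have the same size, so $|\vz_{J\setminus K}|_1\le|\vz_{K\setminus J}|_1=|\vw_{K\setminus J}|_1$. Hence
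\[
|\tilde\vz-\vth|_1=|\vw_K|_1+|\vth_{J\setminus K}|_1\le|\vw_K|_1+|\vw_{J\setminus K}|_1+|\vw_{K\setminus J}|_1\le3|\vw|_{(s)} .\qedhere
\]
\end{proof}

\begin{lem}[Gaussian products]
\label{lem:product}
Let $(U_i,V_i)$, $i=1,\ldots,m$, be i.i.d.\ centered Gaussian pairs with standard deviations $\sigma_U$ and $\sigma_V$. For $0<x\le m$,
\[
\Prob\Big(\Big|\frac1m\sum_{i=1}^mU_iV_i-\E U_1V_1\Big|>4\sigma_U\sigma_V\sqrt{x/m}\Big)\le4e^{-x}.
\]
\end{lem}

\begin{proof}
We may assume $\sigma_U=\sigma_V=1$. Write $U_iV_i=\{(U_i+V_i)^2-(U_i-V_i)^2\}/4$. The variances of $(U_i+V_i)/2$ and $(U_i-V_i)/2$ add up to one. Apply both bounds in (\ref{eqn:lm}) to the two sums of squares, and use $2\sqrt{x/m}+2x/m\le4\sqrt{x/m}$.
\end{proof}

\begin{lem}[Gaussian design]
\label{lem:design}
Let $\vx_1,\ldots,\vx_n$ be i.i.d.\ $N(0,\Sigma)$ with $\max_j\Sigma_{jj}\le1$, and let $n\ge C_1\log p$. Let $\mathcal E_0$ be the event that $\max_j(\hat S_n)_{jj}\le4$ and
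\begin{equation}
\label{eqn:rwy}
\|\vv\|_\Sigma\le4\|\vv\|_{\hat S_n}+36\phi|\vv|_1\qquad\text{for all }\vv\in\R^p .
\end{equation}
Let $\mathcal E=\mathcal E_0\cap\{|\hat S_n\vth-\hat\vb|_\infty\le\lambda\}$. Then $\Prob(\mathcal E)\ge1-C/p$.
\end{lem}

\begin{proof}
Theorem 1 of \cite{rwy10} states that, with probability at least $1-Ce^{-cn}$,
\[
\|\vv\|_{\hat S_n}\ge\tfrac14\|\vv\|_\Sigma-9\big(\max_j\Sigma_{jj}\big)^{1/2}\phi|\vv|_1\qquad\text{for all }\vv.
\]
This implies (\ref{eqn:rwy}). By (\ref{eqn:lm}) with $x=n/2$, the bound on the diagonal fails with probability at most $pe^{-n/2}$. Given a design in $\mathcal E_0$, each entry of $\hat\vb-\hat S_n\vth$ is centered Gaussian with variance at most $4\sigma^2/n$. So the last condition fails with probability at most $2/p$. Taking $C_1$ large completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{rwy11} G. Raskutti, M. J. Wainwright and B. Yu, ``Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, 2011.

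\bibitem{tib96} R. Tibshirani, ``Regression shrinkage and selection via the lasso,'' \emph{J. Roy. Statist. Soc. B}, vol. 58, 1996.

\bibitem{ct07} E. Cand\`es and T. Tao, ``The Dantzig selector: statistical estimation when $p$ is much larger than $n$,'' \emph{Ann. Statist.}, vol. 35, 2007.

\bibitem{brt09} P. J. Bickel, Y. Ritov and A. B. Tsybakov, ``Simultaneous analysis of Lasso and Dantzig selector,'' \emph{Ann. Statist.}, vol. 37, 2009.

\bibitem{rwy10} G. Raskutti, M. J. Wainwright and B. Yu, ``Restricted eigenvalue properties for correlated Gaussian designs,'' \emph{J. Mach. Learn. Res.}, vol. 11, 2010.

\bibitem{zwj14} Y. Zhang, M. J. Wainwright and M. I. Jordan, ``Lower bounds on the performance of polynomial-time algorithms for sparse linear regression,'' in \emph{Proc. COLT}, 2014; arXiv:1402.1918.

\bibitem{gvv24} A. Gupte, N. Vafa and V. Vaikuntanathan, ``Sparse linear regression and lattice problems,'' arXiv:2402.14645, 2024.

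\bibitem{lmw26} H. Lin, V. Mirrokni and D. P. Woodruff, ``The condition-number barrier in sparse least squares,'' arXiv:2608.02588, 2026.

\bibitem{zwj17} Y. Zhang, M. J. Wainwright and M. I. Jordan, ``Optimal prediction for sparse linear models? Lower bounds for coordinate-separable M-estimators,'' \emph{Electron. J. Statist.}, vol. 11, 2017.

\bibitem{bdt24} R.-D. Buhai, J. Ding and S. Tiegel, ``Computational-statistical gaps for improper learning in sparse linear regression,'' in \emph{Proc. COLT}, 2024; arXiv:2402.14103.

\bibitem{kkmr24} J. Kelner, F. Koehler, R. Meka and D. Rohatgi, ``Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps,'' in \emph{Proc. COLT}, 2024; arXiv:2402.15409.

\bibitem{kkmr21} J. Kelner, F. Koehler, R. Meka and D. Rohatgi, ``On the power of preconditioning in sparse linear regression,'' arXiv:2106.09207, 2021.

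\bibitem{kkmr23} J. Kelner, F. Koehler, R. Meka and D. Rohatgi, ``Feature adaptation for sparse linear regression,'' arXiv:2305.16892, 2023.

\bibitem{buhai25} R.-D. Buhai, ``Lasso and partially-rotated designs,'' arXiv:2505.11093, 2025.

\bibitem{cms25} G. Chandrasekaran, R. Meka and K. Stavropoulos, ``Sparse linear regression is easy on random supports,'' arXiv:2511.06211, 2025.

\bibitem{cxw16} X. Chen, M. Xu and W. B. Wu, ``Regularized estimation of linear functionals of precision matrices for high-dimensional time series,'' \emph{IEEE Trans. Signal Process.}, vol. 64, 2016; arXiv:1506.03832.

\bibitem{cll11} T. Cai, W. Liu and X. Luo, ``A constrained $\ell_1$ minimization approach to sparse precision matrix estimation,'' \emph{J. Amer. Statist. Assoc.}, vol. 106, 2011.

\bibitem{jm14} A. Javanmard and A. Montanari, ``Confidence intervals and hypothesis testing for high-dimensional regression,'' \emph{J. Mach. Learn. Res.}, vol. 15, 2014.

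\bibitem{zz14} C.-H. Zhang and S. S. Zhang, ``Confidence intervals for low dimensional parameters in high dimensional linear models,'' \emph{J. Roy. Statist. Soc. B}, vol. 76, 2014.

\bibitem{jn11} A. Juditsky and A. Nemirovski, ``Accuracy guarantees for $\ell_1$-recovery,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, 2011.

\bibitem{pm24} R. Pathak and C. Ma, ``On the design-dependent suboptimality of the Lasso,'' arXiv:2402.00382, 2024.

\bibitem{jzj22} K. Jang, C. Zhang and K.-S. Jun, ``PopArt: efficient sparse regression and experimental design for optimal sparse linear bandits,'' in \emph{Proc. NeurIPS}, 2022.

\bibitem{anw12} A. Agarwal, S. Negahban and M. J. Wainwright, ``Stochastic optimization and sparse statistical recovery: optimal algorithms for high dimensions,'' in \emph{Proc. NIPS}, 2012.

\bibitem{bpp18} G. Bresler, S. M. Park and M. Persu, ``Sparse PCA from sparse linear regression,'' arXiv:1811.10106, 2018.

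\bibitem{anderson55} T. W. Anderson, ``The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities,'' \emph{Proc. Amer. Math. Soc.}, vol. 6, 1955.

\bibitem{lm00} B. Laurent and P. Massart, ``Adaptive estimation of a quadratic functional by model selection,'' \emph{Ann. Statist.}, vol. 28, 2000.

\bibitem{ds01} K. R. Davidson and S. J. Szarek, ``Local operator theory, random matrices and Banach spaces,'' in \emph{Handbook of the Geometry of Banach Spaces}, vol. I, 2001.

\bibitem{fw56} M. Frank and P. Wolfe, ``An algorithm for quadratic programming,'' \emph{Naval Res. Logist. Quart.}, vol. 3, 1956.

\end{thebibliography}

\end{document}
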